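\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\def\norm#1{\|#1\|}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\I}{{\mathcal I}}
\newcommand{\J}{{\mathcal J}}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Large data global well-posedness and scattering for the radial defocusing nonlinear Schr\"odinger equation below $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the defocusing mass-subcritical nonlinear Schr\"odinger equation in dimensions $n\geq3$ is globally well-posed for all radial data in the critical space $\dot H^{s_c}$, in the whole range $-1/2<s_c<0$. No smallness, localization or a priori bound is assumed, and the solutions scatter away from frequency zero. If $s_c>-1/3$ ($s_c>-1/4$ when $n=3$), we also obtain asymptotic completeness for large radial data in an unweighted space $\dot H^{s_c}\cap\dot H^\sigma$. For $n\geq4$ any $\sigma\in(-\frac12,\frac32s_c)$ is allowed. The main point is that the Morawetz inequality makes the flux of mass across a fixed frequency integrable in time.
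\end{abstract}

\section{Introduction}

This paper is concerned with the Cauchy problem for the defocusing nonlinear Schr\"odinger equation
\begin{align}\label{eq:NLS}
i\partial_tu+\Delta u=F(u):=|u|^pu,\qquad u(0)=u_0,
\end{align}
where $u:\R\times\R^n\to\C$, $n\geq3$, $0<p<4/n$ and $u_0$ is radial. The scaling $u\mapsto\lambda^{2/p}u(\lambda^2t,\lambda x)$ preserves the equation and the $\dot H^{s_c}$ norm, where
\[s_c=\frac n2-\frac2p<0.\]
Conservation of mass gives global solutions in $L^2$ \cite{Tsu}, while for general data the problem is ill-posed below $L^2$ \cite{CCT}. Radial data behave better. Using improved Strichartz estimates, Guo and Wang \cite{GW} obtained small data scattering and large data local well-posedness in $\dot H^{s_c}$ for $\frac{1-n}{2n+1}\leq s_c<0$. Small data results based on weighted estimates are due to Hidano \cite{Hid} and to Fang and Wang \cite{FW}.

One expects that smallness is not needed in the defocusing case. The difficulty is that the mass and the energy of such data are both infinite. Killip, Masaki, Murphy and Visan \cite{KMMV} proved, for a range of $p$, that a radial solution is global and scatters \emph{provided} that it stays bounded in $\dot H^{s_c}$. Beceanu, Deng, Soffer and Wu \cite{BDSW} proved global existence, under restrictions on $n$ and $p$, for radial data in $\dot H^{s_c}$ with \emph{compact support}. The classical large data scattering theory for $p<4/n$ uses spatial weights, see \cite{TY,CW}, and see \cite{SW1,SW2} for recent results in weighted spaces. The closest results for $0<s_c<1$ are those of Dodson \cite{Dod1} and of Su and Zhao \cite{SZ}, which reach $H^s$ for all $s>s_c$ for some algebraic nonlinearities.

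We have two aims. The first is to settle global well-posedness at the critical regularity with no additional hypothesis on the radial data. The second is to prove large data scattering in spaces without weights. Note that $H^{s_c}$ contains both $\dot H^{s_c}$ and $L^2$. The space $X^{s_c}$ below is a scale-invariant Strichartz space, defined in Section 2.

\begin{theorem}\label{thm:gwp}
Assume $n\geq3$ and $\frac4{n+1}<p<\frac4n$, that is, $-\frac12<s_c<0$. Let $u_0\in H^{s_c}$ be radial.

(1) There is a unique global radial solution $u\in C(\R:H^{s_c})$ of \eqref{eq:NLS} which belongs to $X^{s_c}(I)$ for every bounded interval $I$. It depends continuously on $u_0$ on bounded intervals. If $u_0\in\dot H^{s_c}$, then $u\in C(\R:\dot H^{s_c})$.

(2) We have $\sup_t\norm{u(t)}_{H^{s_c}}<\infty$, and there exist $u_\pm\in H^{s_c}$ such that for every $N>0$
\[\lim_{t\to\pm\infty}\norm{P_{>N}(u(t)-e^{it\Delta}u_\pm)}_{\dot H^{s_c}}=0.\]
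\end{theorem}

The number $-1/2$ is the limit of local smoothing: below it, free solutions need not be locally square integrable. By (2), scattering can fail only through a cascade to frequency zero. We exclude this cascade under a condition on the low frequencies of the data. Put
\[\sigma_*=\frac{3s_c}2\quad(n\geq4),\qquad \sigma_*=\frac{3s_c}{2(1+s_c)}\quad(n=3).\]

\begin{theorem}\label{thm:scat}
Assume $n\geq4$ and $\frac{12}{3n+2}<p<\frac4n$, or $n=3$ and $\frac87<p<\frac43$, so that $\sigma_*>-\frac12$. Let $-\frac12<\sigma<\sigma_*$, and let $\mathcal H$ be the space of radial elements of $\dot H^{s_c}\cap\dot H^\sigma$. Then for every $u_0\in\mathcal H$ the solution belongs to $X^{s_c}(\R)$, and there exist $u_\pm\in\mathcal H$ such that
\[\lim_{t\to\pm\infty}\norm{u(t)-e^{it\Delta}u_\pm}_{\dot H^{s_c}\cap\dot H^\sigma}=0.\]
The maps $u_0\mapsto u_\pm$ are bijections of $\mathcal H$. If also $u_0\in L^2$, the convergence holds in $L^2$.
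\end{theorem}

Since radial functions in $L^1\cap L^2$ belong to $\mathcal H$, we get

\begin{corollary}
For $n,p$ as in Theorem \ref{thm:scat}, every solution with radial data in $L^1\cap L^2$ scatters in $L^2$.
\end{corollary}

\begin{remark}
The norm of $\mathcal H$ is invariant under the free flow, so the data may contain waves which reach the origin arbitrarily late, with no rate of decay. The extra condition weakens as $p\to4/n$, since $\sigma_*\to0$. We do not prove scattering for all radial data in $\dot H^{s_c}$ (see Remark \ref{rem:loss}), and we do not treat $n=2$.
\end{remark}

We now describe the ideas. After rescaling, any datum is small in the inhomogeneous space $H^{s_c}$, and we show that it stays small for all time. The low frequencies act on the high frequencies as a small short-range potential. The flux of mass between the two parts is quadratic in the high frequencies and in the gradient of the low frequencies, and this gradient is controlled for all time by the Morawetz inequality. For Theorem \ref{thm:scat} we split the solution along a shrinking region of phase space and prove that the pseudo-conformal energy of the inner part decays.

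Several ingredients are borrowed. Frequency splitting and almost conservation laws go back to \cite{Bour,CKSTT}. The Morawetz inequality is that of \cite{LS}, used as a smoothing estimate as in \cite{TVZ}. Local smoothing and the radial Sobolev inequality were combined to obtain long-time estimates in \cite{Dod1}. The strategy of subtracting a small solution and estimating a conformal energy of the remainder is Dodson's \cite{Dod2,Dod3}.

We fix some notation. All functions of $x$ are radial unless they are derivatives or kernels. We write $r=|x|$, $S(t)=e^{it\Delta}$, $\jb{f,g}=\int f\bar g\,dx$ and $\nu=\frac{n-1}2$. The assumption on $p$ gives
\[\nu p>1.\]
Let $0\leq\chi\leq1$ be a smooth radial function which equals $1$ on the unit ball and vanishes outside the ball of radius $2$, and let $\psi=\chi-\chi(2\,\cdot)$. With $D=-i\nabla$, put $P_{\leq N}=\chi(D/N)$, $P_{>N}=1-P_{\leq N}$ and $P_K=\psi(D/K)$. The letters $K,R$ denote dyadic numbers, $A_R=\{R\leq r<2R\}$, and $\kappa_N(x)=N^n\jb{Nx}^{-10n}$. Implicit constants may depend on $n$, $p$ and the fixed exponents.

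Section 2 contains the linear estimates and the local theory. Theorems \ref{thm:gwp} and \ref{thm:scat} are proved in Sections 3 and 4. By time reversal we only consider positive times.

\section{Linear estimates in the radial case}

Space-time norms are taken over an interval $I$ with left endpoint $t_0$, and $\I g(t)=\int_{t_0}^tS(t-t')g(t')dt'$. Put
\begin{align*}
[U]_{q,R}&=R^{-n/q}\norm{U}_{L^q(I\times A_R)},\\
\norm{U}_K&=\norm{P_KU}_{L^\infty_tL^2_x}+\sup_{2\leq q\leq\infty}\sup_x\,K^{\frac2q-\frac n2}\jb{Kx}^\nu\norm{P_KU(\cdot,x)}_{L^q_t}.
\end{align*}
The homogeneous part of the next lemma is essentially in \cite[Section 2]{GW}.

\begin{lemma}\label{lem:dyadic}
For $1<m\leq2$ we have
\[\norm{S(t)f}_K\les\norm{P_Kf}_2,\qquad
\norm{\I g}_K\les K^{\frac n2-\frac2{m'}}\sum_R\jb{KR}^{-\nu}R^n[g]_{m,R}.\]
\end{lemma}

\begin{proof}
By scaling, let $K=1$. The function $j(r)=\int_{\mathbb S^{n-1}}e^{ir\omega_1}d\omega$ satisfies
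\[j(r\rho)=\jb r^{-\nu}\sum_\pm e^{\pm ir\rho}a_\pm(r,\rho),\qquad \tfrac12\leq\rho\leq2,\]
where $a_\pm$ and their $\rho$-derivatives are bounded uniformly in $r$ \cite{Stein}. Since
\[P_1S(t)f(r)=c\int e^{-it\rho^2}\psi(\rho)j(r\rho)\hat f(\rho)\rho^{n-1}d\rho,\]
the first estimate follows from the Hausdorff--Young inequality in the variable $\rho^2$. Its dual bounds $\norm{P_1\I g}_{L^\infty_tL^2_x}$.

Extend $g$ by zero outside $I$. Then $P_1\I g(\cdot,r)=c\int_0^\infty\mathcal K_{r,r'}*g(\cdot,r')\,r'^{n-1}dr'$, where
\[\mathcal K_{r,r'}(t)=1_{t>0}\int e^{-it\rho^2}\psi(\rho)j(r\rho)j(r'\rho)\rho^{n-1}d\rho.\]
The Fourier transform of $\jb r^\nu\jb{r'}^\nu\mathcal K_{r,r'}$ is a sum of four integrals
\[\int e^{ib\rho}a(\rho)(\tau-\rho^2+i0)^{-1}d\rho,\]
with $b\in\R$ and $a$ uniformly smooth and supported in $[\frac12,2]$. These are $O(\jb\tau^{-1})$. This is clear for $\tau\notin[\frac18,8]$. For the other $\tau$ we factor $\tau-\rho^2$ and use that $(\sqrt\tau-\rho+i0)^{-1}$ has a bounded Fourier transform in $\rho$. By the Hausdorff--Young and H\"older inequalities, convolution with $\mathcal K_{r,r'}$ therefore maps $L^m_t$ to $L^q_t$, $2\le q\le\infty$, with norm $O(\jb r^{-\nu}\jb{r'}^{-\nu})$. Integration in $r'$ finishes the proof.
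\end{proof}

Fix $\eta>0$ such that $(p+1)\eta<\nu p-1$ and $\eta<\frac12+s_c$. For Theorem \ref{thm:scat} we also require $\eta<\frac12+\sigma$. For $\eta-\frac12\leq\gamma\leq0$ define
\[\frac2{q_\gamma}=\frac12-\gamma+\eta,\qquad q_c=q_{s_c},\qquad\frac1{m_\gamma}=\max\Big(\frac12,\frac p{q_c}+\frac1{q_\gamma}\Big).\]
Then $q_\gamma\geq2$. Since $2p/q_c=2-\nu p+p\eta$, we have
\begin{align}\label{eq:expo}
\frac{2p}{q_c}+\frac2{q_\gamma}<\frac32-\gamma<2.
\end{align}
Hence $m_\gamma>1$, and for $2\leq k\leq q_\gamma$ and $m\in\{2,m_\gamma\}$
\begin{align}\label{eq:theta}
\theta(k):=\frac n2-\gamma-\frac2k\in(0,\nu),\qquad\tilde\theta(m):=\frac n2+\gamma-\frac2{m'}\in(0,\nu).
\end{align}
We use the norms
\begin{align*}
\norm U_{S^\gamma}&=\big\|K^\gamma\norm U_K\big\|_{\ell^2_K},&
\norm U_{X^\gamma}&=\max_{2\leq k\leq q_\gamma}\big\|R^{\theta(k)}[U]_{k,R}\big\|_{\ell^2_R},\\
\norm U_{LE}&=\sup_RR^{-\frac12}\norm U_{L^2(I\times A_R)},&
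\norm g_{LE^*}&=\sum_RR^{\frac12}\norm g_{L^2(I\times A_R)}.
\end{align*}
By H\"older's inequality the maximum is attained at $k=2$ or $k=q_\gamma$. Finally, $Y^\gamma$ is the sum of the two spaces with norms $\norm{R^{n-\tilde\theta(m)}[g]_{m,R}}_{\ell^2_R}$, $m\in\{2,m_\gamma\}$. In particular $\norm g_{Y^0}\les\norm{rg}_{L^2_{t,x}}$.

\begin{proposition}\label{prop:stri}
For $\eta-\frac12\leq\gamma\leq0$ we have
\begin{gather}
\norm U_{L^\infty_t\dot H^\gamma}+\norm U_{X^\gamma}\les\norm U_{S^\gamma},\qquad\norm{P_KU}_{LE}\les K^{-\frac12}\norm U_K,\label{eq:emb}\\
\norm{S(t)f+\I g}_{S^\gamma}\les\norm f_{\dot H^\gamma}+\norm g_{Y^\gamma},\qquad\norm{\I g}_K\les K^{-\frac12}\norm g_{LE^*},\label{eq:lin}\\
\norm{|U|^pV}_{Y^\gamma}\les\norm U_{X^{s_c}}^p\norm V_{X^\gamma},\qquad\norm{r^{-2}V}_{Y^\gamma}\les\norm V_{X^\gamma}.\label{eq:nonlin}
\end{gather}
On the left-hand sides of \eqref{eq:emb} one may replace $U$ by $P_{\leq N(t)}U$ or $P_{>N(t)}U$, for any measurable $N(t)>0$.
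\end{proposition}

\begin{proof}
By definition and by Lemma \ref{lem:dyadic},
\begin{align*}
R^{\theta(k)}[U]_{k,R}&\les\sum_K(KR)^{\theta(k)}\jb{KR}^{-\nu}K^\gamma\norm U_K,\\
K^\gamma\norm{\I g}_K&\les\sum_R(KR)^{\tilde\theta(m)}\jb{KR}^{-\nu}R^{n-\tilde\theta(m)}[g]_{m,R}.
\end{align*}
Young's inequality and \eqref{eq:theta} give the first estimates in \eqref{eq:emb} and \eqref{eq:lin}. For the second ones, take $q=m=2$ and use $\jb{KR}\geq KR$. To get \eqref{eq:nonlin}, choose $k\in[2,q_\gamma]$ with $1/m_\gamma=p/q_c+1/k$ and apply H\"older's inequality on each annulus; for $r^{-2}V$ take $k=m=2$. The last assertion holds because $|P_{\leq N(t)}P_KU|\les\kappa_K*|P_KU|$ and $\kappa_K*\jb{Kx}^{-\nu}\les\jb{Kx}^{-\nu}$.
\end{proof}

The Hardy--Littlewood maximal operator is bounded on $L^2(r^bdx)$ for $|b|<n$ \cite{Stein}. By interpolation it is bounded on $LE$ and $LE^*$, and so are convolutions with an integrable, radially decreasing majorant. This applies to $P_{\leq N}$, to $\kappa_N$ and to $NP_{>N}\Delta^{-1}\nabla$. Thus
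\begin{align}\label{eq:bern}
\norm{P_{>N}g}_{LE^*}\les N^{-1}\norm{\nabla g}_{LE^*}.
\end{align}
We also use the radial Sobolev inequalities, which follow by integrating from $r$ to $\infty$:
\begin{align}\label{eq:sob}
|f|\les r^{1-\frac n2}\norm{\nabla f}_2,\qquad|f|^{1+\frac k2}\les r^{1-n}\norm f_k^{k/2}\norm{\nabla f}_2\quad(k\geq2).
\end{align}
They show that $L^\infty_tH^1\subset X^\gamma\cap LE$ for $\gamma<0$ and bounded $I$, with a constant which tends to zero with $|I|$. They also give $|P_{\leq2}f|\les\jb x^{-\nu}\norm f_2$. By \eqref{eq:theta} and duality, $g\in Y^\gamma$ implies $\jb x^{-\nu}g\in L^1_{t,x}$ and $P_{\leq2}g\in L^1_tL^2_x$ on bounded intervals.

\begin{lemma}\label{lem:pair}
For dyadic $N$ put $\norm f_{W_N}=\norm f_{LE}+N^{-1/2}\norm f_{L^\infty_tL^2_x}$. Then
\[\iint(|g|+|h|)\,(\kappa_N*|f|)\,dxdt\les\big(\norm g_{LE^*}+N^{\frac12-\gamma}\norm h_{Y^\gamma}\big)\norm f_{W_N}.\]
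\end{lemma}

\begin{proof}
The term with $g$ is immediate. For the other term we rescale to $N=1$ and normalize $\norm f_{W_1}=1$. Let $f_1=\kappa_1*|f|$. Then $[f_1]_{2,R}\les\jb R^{-\nu}$, by the $LE$ bound if $R\geq1$ and by the Cauchy--Schwarz inequality if $R<1$. Since $f_1$ is bounded in $L^\infty_t(H^1\cap L^\infty)$, \eqref{eq:sob} gives $[f_1]_{\infty,R}\les\jb R^{-\nu}$. Hence $[f_1]_{m',R}\les\jb R^{-\nu}$ for $m\in\{2,m_\gamma\}$. We conclude by H\"older's inequality and \eqref{eq:theta}.
\end{proof}

The defocusing sign enters through the following form of the Morawetz inequality (cf. \cite{LS,TVZ}).

\begin{lemma}\label{lem:mor}
Let $w\in C(I:H^1)$ solve $i\partial_tw+\Delta w=\mu(t)F(w)+G$ on a compact interval, where $\mu\geq0$ is smooth and $G\in L^1_tH^1$. Then $\Lambda=|\nabla w|+|w|/r$ satisfies
\[\norm\Lambda_{LE}^2\les\norm w_{L^\infty_tL^2_x}\norm{\nabla w}_{L^\infty_tL^2_x}+\iint|G|\Lambda\,dxdt<\infty.\]
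\end{lemma}

\begin{proof}
Let $a=(R^2+r^2)^{1/2}$. The virial identity reads
\begin{align*}
\frac d{dt}2\im\int\bar w\,\nabla a\cdot\nabla w=&\int\Big(4\nabla^2a(\nabla w,\nabla\bar w)-\Delta^2a\,|w|^2+\frac{2p\mu}{p+2}\Delta a\,|w|^{p+2}\Big)\\
&+O\Big(\int|G|\Lambda\Big).
\end{align*}
Here $|\nabla a|\leq1$, $\nabla^2a\geq R^2a^{-3}$, $0\leq\Delta a\les1/r$, and
\[-\Delta^2a=(n-1)(n-3)a^{-3}+6(n-3)R^2a^{-5}+15R^4a^{-7}.\]
So the first integrand on the right is nonnegative, and it is $\gtrsim R^{-1}\Lambda^2$ on $A_R$. We integrate in time and take the supremum over $R$. The bound is finite by Hardy's inequality.
\end{proof}

By a solution we mean a function in $C(I:H^{s_c})$ which lies in $X^{s_c}$ on compact subintervals and satisfies Duhamel's formula.

\begin{proposition}\label{prop:local}
Let $u_0\in H^{s_c}$ and $\eta-\frac12\leq\gamma\leq0$.

(a) There is a unique maximal solution on $[0,T^*)$, depending continuously on $u_0$ on compact subintervals. If $T^*<\infty$, then $\norm u_{X^{s_c}([0,T^*))}=\infty$.

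(b) If $\norm{S(t-t_0)u(t_0)}_{X^{s_c}(I)}$ is small enough, then $u\in X^{s_c}(I)$.

(c) If $u\in X^{s_c}(I)$ and $u(t_0)\in\dot H^\gamma$, then $u\in C(I:\dot H^\gamma)$. If moreover $\sup I=\infty$, then $S(-t)u(t)$ converges in $\dot H^\gamma$.

(d) For $u_+\in\dot H^{s_c}\cap\dot H^\gamma$ and large $T$, there is a unique solution in $X^{s_c}([T,\infty))$ such that $S(-t)u(t)\to u_+$ in $\dot H^{s_c}\cap\dot H^\gamma$.
\end{proposition}

\begin{proof}
We have $|F(u)-F(u')|\les(|u|+|u'|)^p|u-u'|$. By Proposition \ref{prop:stri}, the Duhamel map is a contraction on a small ball of $X^{s_c}(I)$ whenever the free solution is small there. This smallness holds on short intervals: use Proposition \ref{prop:stri} for $P_{>1}u_0$ and \eqref{eq:sob} for $P_{\leq1}u_0$. For data in $\dot H^{s_c}$ it also holds near $t=\infty$. This gives (a) and (b) in the usual way. On an interval where $\norm u_{X^{s_c}}$ is small, the linear equation $i\partial_tU+\Delta U=|u|^pU$ with the same data as $u$ is solvable in $X^{s_c}\cap X^\gamma$, and uniquely solvable in $X^{s_c}$. Hence $U=u$ and $F(u)\in Y^\gamma$, which gives (c). The same arguments applied from $t=\infty$ give (d).
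\end{proof}

\section{Proof of Theorem \ref{thm:gwp}}

The theorem is a consequence of the following estimate, in which no constant depends on $T$.

\begin{proposition}\label{prop:apriori}
There is $\varepsilon_0>0$ with the following property. Let $u$ be a solution on $[0,T]$ with $\norm{u(0)}_{H^{s_c}}\leq\varepsilon\leq\varepsilon_0$, and put $w=P_{\leq1}u$, $v=P_{>1}u$. Then
\[\norm w_{L^\infty_tL^2_x}+\norm v_{S^{s_c}}\les\varepsilon.\]
Moreover, $g_1=(F(u)-F(w))1_{|v|\leq|w|}$ and $g_2=F(u)-F(w)-g_1$ satisfy
\[\norm{\nabla F(w)}_{LE^*}+\norm{g_1}_{LE^*}+\norm{g_2}_{Y^{s_c}}\les\varepsilon^{p+1}.\]
\end{proposition}

We take this for granted for the moment.

\begin{proof}[\bf Proof of Theorem \ref{thm:gwp}]
By dominated convergence,
\begin{align}\label{eq:scale}
\norm{\lambda^{2/p}u_0(\lambda\,\cdot)}_{H^{s_c}}^2=c\int(\lambda^{-2}+|\xi|^2)^{s_c}|\hat u_0|^2d\xi\to0\quad\text{as }\lambda\to0.
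\end{align}
So we may assume $\norm{u_0}_{H^{s_c}}\leq\varepsilon_0$. Then $v\in X^{s_c}([0,T^*))$ and $w\in L^\infty([0,T^*):H^1)$. If $T^*$ were finite, we would have $u\in X^{s_c}([0,T^*))$, contrary to Proposition \ref{prop:local}(a). Together with Proposition \ref{prop:local}(c), this proves (1) and the bound in (2).

For $N>0$ write $P_{>N}F(u)=P_{>N}(P_{>N/2}F(w)+g_1+g_2)$. By \eqref{eq:bern}, the norm of the last bracket in $LE^*+Y^{s_c}$ on $[T,\infty)$ tends to zero as $T\to\infty$. By \eqref{eq:lin}, $P_{>N}S(-t)u(t)$ converges in $\dot H^{s_c}$. Its limit is $P_{>N}u_+$, where $u_+$ is any weak limit point of $S(-t)u(t)$ in $H^{s_c}$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop:apriori}]
Write $P=P_{\leq1}$, $\Lambda=|\nabla w|+|w|/r$ and
\[B(T)=\norm w_{L^\infty_tL^2_x}+\norm\Lambda_{LE}+\norm v_{X^{s_c}}+\norm v_{LE}.\]
By \eqref{eq:lin} and \eqref{eq:nonlin} we have $v\in S^{s_c}$. As $s_c>-1/2$, \eqref{eq:emb} shows that $\sum_KP_Kv$ converges in $LE$ and that $\norm v_{LE}\les\norm v_{S^{s_c}}$. On a subinterval $I'$, the $LE$ norms of $\Lambda$ and of each $P_Kv$ are $O(|I'|^{1/2})$. Hence $B$ is continuous and $B(0)\les\varepsilon$.

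Since $|w|\les B\jb x^{-\nu}$ and $\nu p>1$, multiplication by $|w|^p$ maps $LE$ to $LE^*$ with norm $O(B^p)$. We have $|g_1|\les|w|^p|v|$ and $|g_2|\les|v|^{p+1}$. Therefore
\begin{align}\label{eq:force}
\norm{\nabla F(w)}_{LE^*}+\norm{g_1}_{LE^*}+\norm{g_2}_{Y^{s_c}}\les B^{p+1}.
\end{align}
We estimate $B$ in three steps.

\medskip\noindent{\bf Step 1.} High frequencies.

The function $v$ solves $(i\partial_t+\Delta)v=P_{>1}(P_{>1/2}F(w)+g_1+g_2)$. By \eqref{eq:lin}, \eqref{eq:bern} and \eqref{eq:force},
\[\norm v_{X^{s_c}}+\norm v_{LE}\les\norm v_{S^{s_c}}\les\varepsilon+B^{p+1}.\]

\noindent{\bf Step 2.} The flux of mass.

We have $Pw=w-Pv$ and $\im(F(u)\bar w)=|u|^p\im(v\bar w)$. Hence
\begin{align}\label{eq:flux}
\frac12\frac d{dt}\norm w_2^2&=\im\jb{F(u),w}-\im\jb{F(u),Pv}\nonumber\\
&=-\im\jb{F(w),v+Pv}-\im\jb{g_1+g_2,Pv}+\int(|u|^p-|w|^p)\im(v\bar w)\,dx.
\end{align}
We claim that each of the last three terms has $L^1_t$ norm $O(B^{p+2})$.

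In the first term we may replace $F(w)$ by $P_{>1/2}F(w)$, and then \eqref{eq:bern} and \eqref{eq:force} apply. For the second term, note that $|Pv|\les\kappa_1*|Pv|$, and that $\norm{Pv}_{W_1}\les B$ because $Pv=w-Pw$. So Lemma \ref{lem:pair} applies.

The integrand of the third term is bounded by a multiple of
\[|w|^p|v|^2+|w||v|^{p+1}1_{|v|>|w|}.\]
The first summand has space-time integral $O(B^{p+2})$. If $p\leq1$, it dominates the second. If $p>1$, then $2<p+1<q_c$ by \eqref{eq:expo}. The $X^{s_c}$ norm gives $[v]_{p+1,R}\les BR^{\frac2{p+1}-\frac2p}$. For $R\geq1$, interpolation between $[v]_{2,R}\les BR^{-\nu}$ and $[v]_{q_c,R}\les BR^{\eta-\nu}$ gives $[v]_{p+1,R}\les BR^{\eta-\nu}$. Consequently
\[\iint|w||v|^{p+1}\les B^{p+2}\Big(\sum_{R<1}R^{n-\frac2p}+\sum_{R\geq1}R^{1-\nu p+(p+1)\eta}\Big)\les B^{p+2}.\]
This proves the claim, and \eqref{eq:flux} yields $\norm w_{L^\infty_tL^2_x}^2\les\varepsilon^2+B^{p+2}$.

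\medskip\noindent{\bf Step 3.} The Morawetz estimate.

We apply Lemma \ref{lem:mor} to $w$, with $G=P(g_1+g_2)-P_{>1}F(w)$. Hardy's and Bernstein's inequalities give $\norm\Lambda_{W_1}\les B$. By Lemma \ref{lem:pair}, \eqref{eq:bern}, \eqref{eq:force} and Step 2,
\[\norm\Lambda_{LE}^2\les\norm w_{L^\infty_tL^2_x}^2+B^{p+2}\les\varepsilon^2+B^{p+2}.\]

Altogether $B\les\varepsilon+B^{1+p/2}$ as long as $B\leq1$. By continuity, $B\les\varepsilon$ if $\varepsilon_0$ is small. The proposition now follows from Step 1 and \eqref{eq:force}.
\end{proof}

\section{Proof of Theorem \ref{thm:scat}}

It is enough to show that $S(-t)u(t)$ converges in $\dot H^{s_c}$. Indeed, Proposition \ref{prop:local}(b) then applies near $t=\infty$, so that $u\in X^{s_c}([0,\infty))$. Part (c) gives convergence in $\dot H^\sigma$, and in $L^2$ if $u_0\in L^2$. Parts (c), (d) and Theorem \ref{thm:gwp} show that $u_0\mapsto u_+$ is a bijection of $\mathcal H$.

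Put $\beta=1-\frac23\sigma$. The hypotheses imply
\begin{align}\label{eq:beta}
1-s_c<\beta<\frac43<\frac{np}2,\qquad\text{and}\quad\beta(1+s_c)>1\ \text{ if }n=3.
\end{align}
Let $\varepsilon>0$ be small. By \eqref{eq:scale} we may assume $\norm{u_0}_{H^{s_c}}\leq\varepsilon$. Approximating $P_{\leq1}u_0$, we find a Schwartz function $\phi$ such that
\[\norm\phi_{H^1}+\norm{u_0-\phi}_{\dot H^{s_c}\cap\dot H^\sigma}\les\varepsilon.\]
Choose $T_0\geq1$ with $\norm{x\phi}_2\leq\varepsilon T_0$, and translate time so that $u(T_0)=u_0$. We have no control of $T_0$, so it is essential that the constants in Steps 1--6 do not depend on it. We write
\[N=N(t)=(T_0/t)^{1/2},\quad\lambda=2tN,\quad T_j=4^jT_0,\quad I_j=[T_j,T_{j+1}],\quad N_j=2^{-j}.\]
Thus $N\lambda\geq2$, and $N\sim N_j$ on $I_j$. With $M=e^{i|x|^2/4t}$, let
\begin{gather*}
\J=\nabla-\frac{ix}{2t}=M\nabla M^{-1}=\frac1{2it}S(t)xS(-t),\\
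\Gamma=\chi(x/\lambda)P_{\leq N},\qquad\Pi=MP_{\leq N}M^{-1}=S(t)\chi(x/\lambda)S(-t).
\end{gather*}

On $I_j$ we use the pseudo-conformal transform $U\mapsto\tilde U$ defined by
\begin{align}\label{eq:pc}
U(t,x)=(T_j/t)^{n/2}M\,\tilde U(-T_j^2/t,\,T_jx/t).
\end{align}
It preserves the $L^2_x$ norm, and it changes the norms of $X^\gamma$, $LE$ and $LE^*$ by bounded factors. It turns $i\partial_t+\Delta$ into $(T_j/t)^2(i\partial_t+\Delta)$ and $\J$ into $(T_j/t)\nabla$. The operator $P_K$ acting on $\tilde U$ corresponds to $S(t)\psi(x/2T_jK)S(-t)$ acting on $U$, and $\Pi$ corresponds to a cutoff at frequency $\lambda/2T_j\sim N_j$.

\medskip\noindent{\bf Step 1.} The decomposition.

Given a function $w$, put $y=u-w$ and
\begin{gather*}
g=1_{Nr\geq1}\,\chi(|y|/|w|)\,(F(u)-F(w)),\qquad h=F(u)-F(w)-g,\\
v=S(t-T_0)(u_0-\phi)-i\I h,\qquad Z=-i\I g,\qquad z=(1-\Pi)Z.
\end{gather*}
Here $t_0=T_0$, and $g=0$ where $w=0$. We determine $w$ by requiring
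\begin{align}\label{eq:dec}
u=w+(1-\Gamma)v+z.
\end{align}
Equivalently, $w(T_0)=\phi+\Gamma(u_0-\phi)$ and
\begin{gather}\label{eq:w}
(i\partial_t+\Delta)w=F(w)+G_1+G_2,\\
G_1=\Gamma h+\Pi g,\qquad G_2=[i\partial_t+\Delta,\Gamma]v+[i\partial_t+\Delta,\Pi]Z.\nonumber
\end{gather}
We note for later use that
\begin{align}\label{eq:omega}
\omega:=u-v=w+z-\Gamma v=S(t-T_0)\phi-i\I(F(w)+g).
\end{align}

Equation \eqref{eq:w} is locally solvable with $w,\J w\in C_tL^2_x$, that is, with $\tilde w\in C_tH^1$. To see this, observe that for fixed $u$ the function $g$ is $O(|w|^{p+1})$ and its derivative in $w$ is $O(|w|^p)$. It is supported in $r\geq1$, where $w$ is bounded by \eqref{eq:sob}. The operators $\Gamma$, $\Pi$ and their commutators map $L^2$ into $MH^1$, and $\Gamma$ also maps $L^{(p+2)'}$ into $MH^1$. Substitute $h=F(u)-F(w)-g$ and $v=u-\omega$. Then $G_1+G_2$ is the sum of a fixed element of $L^1_{loc}(MH^1)$ and of terms which are locally Lipschitz from $L^\infty_t(L^2\cap L^{p+2})$, and also from the $L^2$ Strichartz space, to $L^1_t(MH^1)$ on bounded sets of $L^\infty_t(MH^1)$. So the subcritical $H^1$ contraction argument \cite[Chapter 4]{Caz} applies to $\tilde w$. The solution continues as long as $\norm w_2+\norm{\J w}_2$ stays bounded.

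Define
\[E(t)=\frac12\norm{\J w}_2^2+\frac1{p+2}\norm w_{p+2}^{p+2}.\]
We work on an interval of existence $[T_0,T]$, and intersect each $I_j$ with it. Let
\[B=\varepsilon+\sup_t\big(\norm w_2+N^{-\beta}E^{\frac12}\big)+\norm y_{X^{s_c}}+\norm y_{X^\sigma}+\big\|N_j^{\frac12+\sigma}\norm y_{LE(I_j)}\big\|_{\ell^2_j}.\]
As in Section 3, $B$ is finite and continuous in $T$, and $B\les\varepsilon$ for $T=T_0$. We assume $B\leq1$ and put $\delta=\varepsilon+B^{1+p/2}$. Steps 2--6 will show that $B\les\delta$.

\medskip\noindent{\bf Step 2.} The potential $|w|^p$.

We claim that for some $\alpha>0$
\begin{align}\label{eq:pot}
|w|^p\les B^{p/2}\begin{cases}r^{-2},&Nr\leq2,\\ N^2(Nr)^{-1-\alpha},&Nr\geq1.\end{cases}
\end{align}
Applying \eqref{eq:sob} to $M^{-1}w$, we get
\[|w|\les BN^\beta r^{1-\frac n2},\qquad|w|\les(B^2N^{2\beta}r^{1-n})^{\frac2{p+4}},\qquad|w|\les BN^{\frac\beta2}r^{-\nu}.\]
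The first bound gives $r^2|w|^p\les(BN^\beta r^{1-s_c})^p$, which settles the case $Nr\leq2$ by \eqref{eq:beta}. The second bound and \eqref{eq:beta} give
\[|w|^p\les B^{p/2}N^2(Nr)^{-\frac{2p(n-1)}{p+4}}.\]
This is enough when $n\geq4$, because then $p(2n-3)\geq p(n+1)>4$. When $n=3$, take the geometric mean of the second and third bounds, with weight $\vartheta=(p+4)(p-1)/p^2\in(0,1)$ on the second. The result is $|w|^p\les B^{p/2}N^{\beta(1+s_c)}r^{-1}$. Since $\beta(1+s_c)>1$, a slightly smaller $\vartheta$ gives $|w|^p\les B^{p/2}Nr^{-1-\alpha}$. This proves \eqref{eq:pot}.

By construction, $|g|\les1_{Nr\geq1}|w|^p|y|$ and $|h|\les|y|^{p+1}+1_{Nr<1}|w|^p|y|$. Put $d_j=\norm g_{LE^*(I_j)}$. Then $d_j\les B^{p/2}N_j\norm y_{LE(I_j)}$ by \eqref{eq:pot}. Using also \eqref{eq:nonlin} and \eqref{eq:lin}, we obtain
\begin{align}\label{eq:gh}
\norm{N_j^{\sigma-\frac12}d_j}_{\ell^2_j}+\norm h_{Y^{s_c}\cap Y^\sigma}+\norm v_{S^{s_c}\cap S^\sigma}\les\delta.
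\end{align}

\noindent{\bf Step 3.} The estimate of $y=(1-\Gamma)v+z$.

Proposition \ref{prop:stri} gives $\norm{(1-\Gamma)v}_{X^{s_c}\cap X^\sigma}\les\delta$. Write
\[(1-\Gamma)v=P_{>N}v+(1-\chi(x/\lambda))P_{\leq N}v.\]
The second term is supported in $r\geq\lambda$, and $|I_j|/\lambda\sim N_j^{-1}$ on $I_j$. Hence
\[\norm{(1-\Gamma)v}_{LE(I_j)}\les\sum_K\max(K,N_j)^{-\frac12}\norm v_K.\]
Since $-\frac12<\sigma<0$, Young's inequality shows that these numbers, multiplied by $N_j^{1/2+\sigma}$, have $\ell^2$ norm $\les\norm v_{S^\sigma}\les\delta$.

We turn to $z$. For $i<j$, apply \eqref{eq:lin} to the transform \eqref{eq:pc} on $I_i$, at frequency $4^{j-i}K$. This gives
\[\Big\|\psi(x/2T_jK)\int_{I_i}S(-t)g(t)\,dt\Big\|_2\les2^{i-j}K^{-\frac12}d_i.\]
Summing over $i$ bounds $P_K\tilde Z$ at the initial time of $I_j$. Applying Lemma \ref{lem:dyadic} and \eqref{eq:lin} to the transform on $I_j$, we find
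\begin{align}\label{eq:Z}
\norm{\tilde Z}_K\les K^{-\frac12}e_j,\qquad e_j:=\sum_{i\leq j}2^{i-j}d_i.
\end{align}
Because $\sigma>-\frac12$, \eqref{eq:gh} implies $\norm{N_j^{\sigma-1/2}e_j}_{\ell^2_j}\les\delta$. Only frequencies $K\gtrsim N_j$ contribute to $\tilde z$. So \eqref{eq:emb} gives, for $\gamma\in\{\sigma,s_c\}$,
\[\norm z_{X^\gamma(I_j)}\les N_j^{\gamma-\frac12}e_j,\qquad\norm z_{LE(I_j)}\les N_j^{-1}e_j.\]
The time exponents in $X^\gamma$ are at least $2$, so $\norm z_{X^\gamma}^2\leq\sum_j\norm z_{X^\gamma(I_j)}^2$. We conclude that the three terms of $B$ which involve $y$ are $O(\delta)$. The same bounds show that
\begin{align}\label{eq:zmass}
\norm{z(t)}_2+\norm{\Gamma v(t)}_2+N^{-1}\norm{\J\Gamma v(t)}_2\les\delta N^{-\sigma}.
\end{align}

\noindent{\bf Step 4.} The Morawetz estimate.

In this step and the next, space-time norms are taken over $I_j$. Since $1/\lambda\les N$, and $r/t\les N$ on the support of $\chi(x/\lambda)$, we have
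\[|G_1|+N_j^{-1}|\J G_1|\les H:=\kappa_{N_j}*(|g|+|h|).\]
By Lemma \ref{lem:pair} and \eqref{eq:gh},
\begin{align}\label{eq:G1}
\iint H|f|\,dxdt\les\delta N_j^{\frac12-\sigma}\norm f_{W_{N_j}}.
\end{align}
The first commutator in $G_2$ is a sum of bounded multiples of operators $t^{-1}b_1(x/\lambda)b_2(D/N)$ with fixed $b_1,b_2\in C_0^\infty$. The second is $t^{-1}Mb_3(D/N)M^{-1}$ with $b_3\in C_0^\infty(\R^n\setminus0)$. Hence \eqref{eq:gh}, \eqref{eq:Z} and Bernstein's inequality give
\begin{align}\label{eq:G2}
\norm{G_2}_{L^1_tL^2_x}+N_j^{-1}\norm{\J G_2}_{L^1_tL^2_x}+N_j^{-\frac{np}{2(p+2)}}\norm{G_2}_{L^1_tL^{p+2}_x}\les\delta N_j^{-\sigma}.
\end{align}

Now let $\Lambda=|\J w|+|w|/r$. By Hardy's inequality, $\norm\Lambda_{L^\infty_tL^2_x}\les BN_j^\beta$. We apply Lemma \ref{lem:mor} to $\tilde w$ and use \eqref{eq:G1}, \eqref{eq:G2} and $\delta\les B$. This yields
\[\norm\Lambda_{LE}^2\les B^2N_j^\beta+BN_j^{\frac12-\sigma}\big(\norm\Lambda_{LE}+BN_j^{\beta-\frac12}\big).\]
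Both $\frac12-\sigma$ and $\beta-\frac12$ exceed $\frac\beta2$. Therefore
\begin{align}\label{eq:morj}
\norm\Lambda_{W_{N_j}}\les BN_j^{\beta/2}.
\end{align}

\noindent{\bf Step 5.} The pseudo-conformal energy.

The pseudo-conformal law \cite[Chapter 7]{Caz}, which is the energy identity for $\tilde w$, gives
\[\frac d{dt}(t^2E)\leq\Big(2-\frac{np}2\Big)\frac t{p+2}\norm w_{p+2}^{p+2}+t^2Q,\]
where
\[Q=\sum_{l=1,2}\int\big(|\J w||\J G_l|+|F(w)||G_l|\big)dx.\]
Since $np<4$, it follows that $\frac d{dt}(t^{np/2}E)\leq t^{np/2}Q$. We claim that
\begin{align}\label{eq:Q}
\int_{I_j}Q\,dt\les\delta BN_j^{2\beta}.
\end{align}
First, by \eqref{eq:G1}, \eqref{eq:morj} and the definition of $\beta$,
\begin{align}\label{eq:main}
\iint|\J w||\J G_1|\les\delta BN_j^{\frac32-\sigma+\frac\beta2}=\delta BN_j^{2\beta}.
\end{align}
Next, \eqref{eq:pot} gives $|F(w)|\les N_j\Lambda$ for $N_jr\geq1$, and $|F(w)|\les r^{-1}\Lambda$ for $N_jr\leq1$. On the latter ball $H(t,\cdot)$ is comparable to a constant, and $r^{-1}$ is square integrable. By the Cauchy--Schwarz inequality, $\int|F(w)|H\les N_j\int fH$, where
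\[f=\Lambda+N_j^{n/2}\norm{\Lambda(t)}_{L^2(N_jr\leq1)}1_{N_jr\leq1}.\]
As $\norm f_{W_{N_j}}\les\norm\Lambda_{W_{N_j}}$, the integral of $|F(w)||G_1|$ also obeys the bound \eqref{eq:main}.

Finally, we have $1-\sigma\geq\beta$ and
\[\frac{np}2-\sigma(p+2)=2-2\sigma+p(s_c-\sigma)\geq2\beta.\]
So \eqref{eq:G2} gives $\norm{\J G_2}_{L^1_tL^2_x}\les\delta N_j^\beta$ and $\norm{G_2}_{L^1_tL^{p+2}_x}\les\delta N_j^{2\beta/(p+2)}$. H\"older's inequality and $E\les B^2N_j^{2\beta}$ complete the proof of \eqref{eq:Q}.

Since $2\beta<np$, we obtain for $t\in I_j$
\[E(t)\les N_j^{np}\Big(\varepsilon^2+\delta B\sum_{i\leq j}N_i^{2\beta-np}\Big)\les\delta BN_j^{2\beta}.\]

\noindent{\bf Step 6.} The mass.

By \eqref{eq:omega} and \eqref{eq:zmass}, it suffices to bound $\omega=u-v$ in $L^2$. Proposition \ref{prop:apriori} and \eqref{eq:gh} give $\norm{P_{\leq1}\omega}_2\les\delta$.

For $P_{>1}\omega$ we use the Duhamel formula in \eqref{eq:omega}. By \eqref{eq:lin}, the operator $P_{>1}\I$ maps $LE^*+Y^0+L^1_tL^2_x$ into $L^\infty_tL^2_x$. The contribution of $g$ is $\les\sum_jd_j\les\delta$. Split $F(w)=F_1+F_2$ with $F_1=\chi(Nx)F(w)$. By \eqref{eq:pot} and \eqref{eq:morj},
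\[\norm{F_1}_{Y^0(I_j)}\les B^{p/2}\norm{\Lambda1_{Nr\leq2}}_{L^2(I_j\times\R^n)}\les\delta N_j^{(\beta-1)/2}.\]
Since $|\nabla w|\leq|\J w|+r|w|/t$, we also have
\[|\nabla F_2|\les1_{Nr\geq1}|w|^p\Lambda+B^{p/2}Nt^{-1}|w|.\]
On $I_j$ these two terms have norm $O(\delta N_j)$ in $LE^*$ and in $L^1_tL^2_x$, respectively. As in \eqref{eq:bern}, the same bound holds for $P_{>1/2}F_2$ in $LE^*+L^1_tL^2_x$. Because $\beta>1$, we can sum over $j$, and we get $\norm{w(t)}_2\les\delta$.

Steps 3, 5 and 6 give $B\les\delta+(\delta B)^{1/2}$, and hence $B\les\varepsilon+B^{1+p/2}$. If $\varepsilon$ is small, continuity shows that $w$ exists on $[T_0,\infty)$ with $B\les\varepsilon$.

\medskip\noindent{\bf Step 7.} Scattering.

From now on the constants may depend on $T_0$, so that $t\sim N^{-2}$. Put $a=-s_c$. We use the inequalities of Hardy and H\"older in the form
\begin{align}\label{eq:hardy}
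\norm f_{\dot H^{s_c}}\les\norm{r^af}_2\leq\norm f_2^{1-a}\norm{xf}_2^a.
\end{align}
We treat the four terms of $u=v-\Gamma v+z+w$ in turn. Since $h\in Y^{s_c}([T_0,\infty))$, the function $S(-t)v(t)$ converges in $\dot H^{s_c}$. By \eqref{eq:zmass}, \eqref{eq:Z} and \eqref{eq:hardy}, for $t\in I_j$
\[\norm{\Gamma v}_{\dot H^{s_c}}+\norm z_{\dot H^{s_c}}\les(tN)^aN^{-\sigma}+\sum_{K\gtrsim N}(tK)^aK^{-\frac12}e_j\les N^{s_c-\sigma},\]
which tends to zero.

Finally, let $f=S(-t)w(t)-S(-T_j)w(T_j)$ with $t\in I_j$. Step 5 gives $\norm{xf}_2\les N_j^{\beta-2}$. Since $g$ is supported in $Nr\geq1$,
\[\norm g_{L^1_tL^2_x(I_j)}\les|I_j|^{\frac12}N_j^{\frac12}d_j\les N_j^{-\sigma}.\]
Let $\frac1k=\frac{np}{4(p+2)}$, so that $(k,p+2)$ is a classical admissible pair. By \eqref{eq:omega}, \eqref{eq:zmass}, the Strichartz estimate \cite{Caz} and Step 5,
\[\norm f_2\les N_j^{-\sigma}+\norm{F(w)}_{L^{k'}_tL^{(p+2)'}_x(I_j)}\les N_j^{-\sigma}+N_j^{-\frac2{k'}+\frac{2\beta(p+1)}{p+2}}\les N_j^{\beta-1}.\]
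For the last inequality, note that $-\sigma\geq\beta-1$ and
\[-\frac2{k'}+\frac{2\beta(p+1)}{p+2}=a+\frac{2(p+1)}{p+2}(\beta-1-a)\geq\beta-1.\]
Thus $\norm f_{\dot H^{s_c}}\les N_j^{\beta-1-a}$ by \eqref{eq:hardy}, and this is summable in $j$ by \eqref{eq:beta}. Hence $S(-t)u(t)$ converges in $\dot H^{s_c}$, and Theorem \ref{thm:scat} is proved. \qed

\begin{remark}\label{rem:loss}
For $n\geq4$ the gap between $\sigma_*$ and $s_c$ comes from \eqref{eq:morj}, which involves the mass as well as the energy of $w$. The size suggested by scaling and the energy alone is $N_j^{\beta-1/2}$ rather than $N_j^{\beta/2}$. To reach $\sigma=s_c$ by this method one would need a substitute for \eqref{eq:morj} that is independent of the mass. We do not know such an estimate.
\end{remark}

\footnotesize
\begin{thebibliography}{99}
\bibitem{BDSW} M. Beceanu, Q. Deng, A. Soffer, Y. Wu, Large global solutions for nonlinear Schr\"odinger equations I, mass-subcritical cases, arXiv:1809.09831.
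\bibitem{Bour} J. Bourgain, Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity, Internat. Math. Res. Notices (1998), 253--283.
\bibitem{Caz} T. Cazenave, Semilinear Schr\"odinger equations, Courant Lecture Notes in Mathematics 10, 2003.
\bibitem{CW} T. Cazenave, F. B. Weissler, Rapidly decaying solutions of the nonlinear Schr\"odinger equation, Comm. Math. Phys. 147 (1992), 75--100.
\bibitem{CCT} M. Christ, J. Colliander, T. Tao, Ill-posedness for nonlinear Schr\"odinger and wave equations, arXiv:math/0311048.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Almost conservation laws and global rough solutions to a nonlinear Schr\"odinger equation, Math. Res. Lett. 9 (2002), 659--682.
\bibitem{Dod1} B. Dodson, Global well-posedness and scattering for nonlinear Schr\"odinger equations with algebraic nonlinearity when $d=2,3$ and $u_0$ is radial, arXiv:1405.0218.
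\bibitem{Dod2} B. Dodson, Scattering for the defocusing, cubic nonlinear Schr\"odinger equation with initial data in a critical space, arXiv:2110.06987.
\bibitem{Dod3} B. Dodson, Sharp global well-posedness and scattering for the radial nonlinear intercritical wave equation, arXiv:2311.06309.
\bibitem{FW} D. Fang, C. Wang, Weighted Strichartz estimates with angular regularity and their applications, arXiv:0802.0058.
\bibitem{GW} Z. Guo, Y. Wang, Improved Strichartz estimates for a class of dispersive equations in the radial case and their applications to nonlinear Schr\"odinger and wave equations, arXiv:1007.4299.
\bibitem{Hid} K. Hidano, Nonlinear Schr\"odinger equations with radially symmetric data of critical regularity, Funkcial. Ekvac. 51 (2008), 135--147.
\bibitem{KMMV} R. Killip, S. Masaki, J. Murphy, M. Visan, The radial mass-subcritical NLS in negative order Sobolev spaces, arXiv:1804.06753.
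\bibitem{LS} J. E. Lin, W. A. Strauss, Decay and scattering of solutions of a nonlinear Schr\"odinger equation, J. Funct. Anal. 30 (1978), 245--263.
\bibitem{SW1} J. Shen, Y. Wu, Scattering for defocusing mass sub-critical NLS, arXiv:2310.14688.
\bibitem{SW2} J. Shen, Y. Wu, Global well-posedness for the defocusing 3D quadratic NLS in the sharp critical space, arXiv:2410.04337.
\bibitem{Stein} E. M. Stein, Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals, Princeton University Press, 1993.
\bibitem{SZ} Q. Su, Z. Zhao, Global well-posedness and scattering for the three-dimensional defocusing cubic Schr\"odinger equation in $H^s$, $s>\frac12$, arXiv:2609.24830.
\bibitem{TVZ} T. Tao, M. Visan, X. Zhang, Global well-posedness and scattering for the mass-critical nonlinear Schr\"odinger equation for radial data in high dimensions, arXiv:math/0609692.
\bibitem{Tsu} Y. Tsutsumi, $L^2$-solutions for nonlinear Schr\"odinger equations and nonlinear groups, Funkcial. Ekvac. 30 (1987), 115--125.
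\bibitem{TY} Y. Tsutsumi, K. Yajima, The asymptotic behavior of nonlinear Schr\"odinger equations, Bull. Amer. Math. Soc. 11 (1984), 186--188.
\end{thebibliography}
\end{document}
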